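# Universality for the maximum of the characteristic polynomial of Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the centered logarithm of the characteristic polynomial of an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) Wigner matrix. We prove that its maximum over any interval in the bulk is $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ plus a tight remainder, as the Fyodorov–Hiary–Keating conjecture predicts. The entries may be discrete, and the result covers both the real and the imaginary part. We also describe how the law of the maximum depends on the entries, although we do not prove that the remainder converges in law. The same method shows that, for smooth entries, the joint law of all $N$ eigenvalues is close in total variation to an explicit deformation of the Gaussian spectrum. The proofs apply the Green function comparison strategy on two scales. Applications to eigenvalue rigidity and to tests based on the spectrum are given.

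## 1. Introduction

Extreme values of logarithmically correlated fields arise in branching random walks, in the planar Gaussian free field, in number theory and in random matrix theory. Fyodorov, Hiary and Keating [FHK] conjectured that the maximum of the log-characteristic polynomial of a Haar unitary matrix is $\log N-\frac34\log\log N$ plus a term that converges in law. Fyodorov and Simm [FS] formulated the counterpart for the GUE.

Our concern is the same question for matrices with independent entries. Let $H$ be a Wigner matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$, let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, and set
$$L_H(z)=\sum_{i=1}^N\log(z-\lambda_i)-N\int\log(z-x)\rho(x)\,dx,\qquad \Im z>0 .$$
On the real line we take boundary values. Thus $\Re L_H(E)$ is the centered value of $\log|\det(H-E)|$, and $\pi^{-1}\Im L_H(E)$ is the centered number of eigenvalues above $E$.

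For the circular ensembles the problem is well understood. The first two terms were obtained in [ABB] and [PZ1]. Tightness of the remainder is due to Chhaibi, Madaule and Najnudel [CMN], and its convergence to Paquette and Zeitouni [PZ2]. For the GUE, the leading term was found in [LP] and [CFLW]. Augeri and Zeitouni [AZ] reached the second term of the real part for the Gaussian ensembles through their tridiagonal models.

The closest earlier work is that of Bourgade, Lopatto and Zeitouni [BLZ], who obtained the leading term for all Wigner matrices. For matrices with a Gaussian component of fixed size, they also showed that the maximum differs from the Gaussian one by a tight quantity. Finer universality for this problem is mentioned as a goal in [Z]. To our knowledge, the second term was open for general Wigner matrices, and tightness was open even for the GOE and GUE.

We obtain both by the Green function comparison strategy. It originates in [TV, EYY1, EYY2], and we follow the form in which Bao, Pan and Zhou [BPZ] used it for the largest eigenvalue of sample covariance matrices. We first state the results and then explain what has to be added to that strategy.

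### 1.1. Main results

**Condition 1.1.** A *Wigner matrix* $H=(h_{ij})$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) and satisfies the following.

(i) (On independence.) The entries $h_{ij}$, $i\le j$, are independent. The variables $\sqrt Nh_{ij}$, $i<j$, are copies of $\xi$, and the $\sqrt Nh_{ii}$ are copies of $\zeta$. These laws may depend on $N$. If $\beta=2$, then $\Re\xi$ and $\Im\xi$ are independent and have the same variance.

(ii) (On moments.) We have $\mathbb E\xi=\mathbb E\zeta=0$, $\mathbb E|\xi|^2=1$, and $\mathbb E|\xi|^p+\mathbb E|\zeta|^p\le C_p$ for every $p$.

The *parameters* of $H$ are
$$w=\mathbb E\zeta^2,\qquad \kappa=\mathbb E|\xi|^4-1-2/\beta,\qquad v=4/\beta+2\kappa\ge0 .$$
We write $W$ for a GOE or GUE matrix, for which $w=2/\beta$ and $\kappa=0$. Fix $\omega\in\{1,\mathrm i,-\mathrm i\}$ and put
$$\mathcal M(L,I)=\sup_{E\in I}\Re\big(\omega L(E)\big),\qquad m_N=\sqrt{2/\beta}\,\Big(\log N-\frac34\log\log N\Big),$$
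where the eigenvalues themselves are omitted from the supremum.

**Theorem 1.2 (The maximum up to tightness).** *Let $H$ be a Wigner matrix, and let $I\subset(-2,2)$ be a fixed compact interval of positive length. Then $\mathcal M(L_H,I)-m_N$ is tight.*

The next result concerns the law of the maximum. Let $q(z)=\int(z-x)^{-1}\rho(x)dx$, so that $q+q^{-1}=z$ and $|q|\le1$. Take $Y_1\sim\mathcal N(0,w)$ and $Y_2\sim\mathcal N(w-1,v)$, with $Y_1,Y_2,W$ independent, and define
$$\Delta_1=Y_1-\operatorname{Tr}W,\qquad\Delta_2=Y_2-\operatorname{Tr}W^2+N,\qquad \widetilde L=L_W-\Delta_1q-\frac{\Delta_2}2q^2-\frac\kappa4q^4 .$$
We denote by $I_r$ the closed $r$-neighborhood of $I$.

**Theorem 1.3 (Universality of the law).** *There is a constant $c>0$ such that, for every Wigner matrix, all large $N$, all intervals $I\subset[-3,3]$ and all real $s$,*
$$\mathbb P\big(\mathcal M(L_H,I)>s\big)\le\mathbb P\big(\mathcal M(\widetilde L,I_{N^{-1/2}})>s-N^{-c}\big)+N^{-c}.$$
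*The same holds with $L_H$ and $\widetilde L$ exchanged.*

For smooth entries we can compare the entire spectrum.

**Definition 1.4.** We call $H$ *smooth* if the laws of $\xi,\zeta$ do not depend on $N$ and each of their real components has a positive density $p$ with $|p^{(j)}(x)|\le C_j(1+|x|)^{C_j}p(x)$ for all $j$.

Let $x$ be the ordered spectrum of $W$, and let $\mathbb G$ be its law. Let $\hat x$ be the increasing affine image of $x$ with $\sum\hat x_i=0$ and $\sum\hat x_i^2=N$. Set
$$y_i=\frac{Y_1}N+\Big|1+\frac{Y_2}N\Big|^{1/2}\hat x_i,\qquad \mu_i=y_i+\frac{\kappa}{4N}(y_i^3-2y_i),\tag{1.1}$$
and let $\mathbb Q_{w,\kappa}$ be the law of $\mu$ arranged in increasing order.

**Theorem 1.5 (Universality of the whole spectrum).** *There is a constant $c>0$ such that, for every smooth Wigner matrix and all large $N$,*
$$d_{\rm TV}\big(\mathrm{Law}(\lambda_1,\dots,\lambda_N),\mathbb Q_{w,\kappa}\big)\le N^{-c}.$$

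**Remark 1.6.** We do not prove that $\mathcal M(L_H,I)-m_N$ converges in law. Theorem 1.3 reduces that part of the conjecture to a question about the Gaussian ensembles. Some regularity is needed in Theorem 1.5, because discrete entries give a discrete spectral law.

### 1.2. Basic notions

Let $F$ be the distribution function of $\rho$, and let $\gamma_i=F^{-1}(i/N)$. A *configuration* is a random ordered vector $\lambda\in\mathbb R^N$. We define $L_\lambda$ as above, and put
$$\psi_\lambda(t)=\#\{i:\lambda_i\le t\}-NF(t),\qquad \mathcal S_\lambda(f)=\sum_if(\lambda_i)-N\int f\rho=-\int f'\psi_\lambda .$$
Let $\|\mathcal S\|_*=\sup\{|\mathcal S(f)|:\|f\|_{C^6}\le1\}$. For two random functionals we write
$$\mathcal S\approx\mathcal S'\qquad\text{if}\qquad\mathbb E\min(1,\|\mathcal S-\mathcal S'\|_*)=O(N^{-c_0}).$$
Here $c_0\in(0,1/10)$ is an absolute constant, fixed in Section 5.

We use the Chebyshev polynomials $P_k(2\cos\alpha)=2\cos k\alpha$ and $U_k(2\cos\alpha)=\sin((k+1)\alpha)/\sin\alpha$. The $U_k$, $k\ge0$, are orthonormal for $\rho$. With $f[s,t]$ denoting a divided difference,
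$$\begin{gathered}P_k'=kU_{k-1},\qquad P_k=U_k-U_{k-2},\qquad tU_{k-1}=U_k+U_{k-2},\\ U_k[s,t]=\sum_{l=0}^{k-1}U_l(s)U_{k-1-l}(t),\qquad \int\frac{U_k(t)\rho(t)}{z-t}\,dt=q^{k+1}.\end{gathered}\tag{1.2}$$
For $k\ge1$, the coefficient of $P_k$ in the expansion of $f$ is $\hat f_k=k^{-1}\int f'U_{k-1}\rho$. It satisfies $|\hat f_k|\le Ck^{-6}\|f\|_{C^6}$.

Put $\nu_k^0=(2/\beta-1)\mathbf 1_{\{k\text{ even}\}}$. Let $Z_1,Z_2,\dots$ be independent Gaussian variables with means and variances
$$\nu_k=\nu_k^0+(w-2/\beta)\delta_{k2}+\kappa\delta_{k4},\qquad \sigma_1^2=w,\quad\sigma_2^2=v,\quad\sigma_k^2=2k/\beta\ \ (k\ge3).$$
Then $\mathcal Z(f)=\sum_{k\ge1}\hat f_kZ_k$ is the classical limit of the linear statistics [BY, LyP].

Dyson Brownian motion (DBM) is the solution of
$$d\lambda_i=\sqrt{\frac2{\beta N}}\,dB_i+\Big(\frac1N\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-\frac{\lambda_i}2\Big)dt .\tag{1.3}$$
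From any configuration it has a unique strong solution, with no collisions at positive times, and it is reversible for $\mathbb G$. Started from the spectrum of $A$, its law at time $t$ is that of the spectrum of $e^{-t/2}A+(1-e^{-t})^{1/2}W$; see [AGZ, Section 4.3]. We denote its generator by $\mathcal L$ and its semigroup by $\mathcal P_t$.

### 1.3. Sketch of the proof

As in [BPZ], we squeeze the extreme statistic between smooth functionals of the Green function and replace the entries one at a time. This requires Green function bounds below the eigenvalue spacing. We obtain them by the detour of [BPZ, Section 5]: a bound on a larger scale controls the eigenvectors, which then control the smaller scale.

This comparison allows us to add a Gaussian component of variance $N^{-c}$, and no more. Such a component does not relax the first $N^{c}$ Chebyshev modes, and these modes contribute a multiple of $\log N$ to the maximum. We overcome this in three steps.

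1. A second Green function comparison identifies the joint law of polynomially many modes.
2. If the low modes of two rigid configurations agree to polynomial precision, then DBM brings their *laws* together in total variation within a polynomially short time.
3. We replace a macroscopic part of the spectrum by an arc of a circular ensemble, keeping the low modes unchanged. Step 2 then lets us import the theorem of [CMN].

Steps 2 and 3 are the main new points. Several tools are borrowed. The smoothed maximum appears in [LLM, BLZ], and the coupling of two DBMs through their noise is from [BEYY]. The fast relaxation of high modes underlies [ESY]. Stein's method through the generator follows [W, LLW]. Other sources are named where they are used.

### 1.4. Notation and organization

An event holds *with high probability* if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\varepsilon Y$ with high probability for every $\varepsilon>0$. The Euclidean norm is $|\cdot|$, and $G(z)=(H-z)^{-1}$. Constants $C$ appearing as exponents of $K$ below are absolute. We write $H=\sum_\alpha h_\alpha E_\alpha$, where $h_\alpha$ runs over the independent real coordinates $h_{ii}$, $\Re h_{ij}$ and, if $\beta=2$, $\Im h_{ij}$.

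A configuration is *rigid* if $|\lambda-\gamma|\prec N^{-1/2}$. In that case $\sum|\lambda_i-\gamma_i|\prec1$, and hence, simultaneously for all $f$,
$$|\mathcal S_\lambda(f)|\prec\sup\{|f'(t)|:|t|\le2+N^{-1/3}\}.\tag{1.4}$$

Section 2 gives two applications, and Section 3 collects the inputs. Section 4 proves the main results from four statements that are established in Sections 5–7.

## 2. Applications

**Corollary 2.1 (Sharp rigidity).** *In the setting of Theorem 1.2, and for either sign, the sequence*
$$\max_{i:\gamma_i\in I}\big(\pm\pi N\rho(\gamma_i)(\lambda_i-\gamma_i)\big)-m_N$$
*is tight.*

*Proof.* We have $\Im L_H=-\pi\psi_\lambda$, and $\psi_\lambda$ decreases between consecutive eigenvalues. Its one-sided limits at the eigenvalues are $i-NF(\lambda_i)+O(1)$. By Theorem 3.1(ii) below, in the bulk these equal $-N\rho(\gamma_i)(\lambda_i-\gamma_i)+O(1)$. Now apply Theorem 1.2, with $\omega=\pm\mathrm i$, to a slightly smaller and a slightly larger interval. ∎

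The second application describes what the spectrum reveals about the law of the entries.

**Corollary 2.2 (Tests based on the spectrum).** *If $H$ is smooth, the law of its spectrum and $\mathbb G$ are mutually contiguous. Their total variation distance tends to zero if and only if $w=2/\beta$ and $\kappa=0$.*

*Proof.* By Theorem 1.5 and Lemma 6.1, the law of the spectrum is within $o(1)$ of $\mathbf 1_\Omega\Lambda\,\mathbb G$, in the notation of that lemma. Under both laws, $\Omega$ has high probability, and $\log\Lambda$ is tight by Theorem 4.2. This gives contiguity. If $w=2/\beta$ and $\kappa=0$, then $\Lambda=1$. Otherwise $(\operatorname{Tr}H,\operatorname{Tr}H^2-N)$ has different limits in the two ensembles. ∎

## 3. Local law, circular ensembles and Chebyshev modes

**Theorem 3.1 (Local semicircle law [EYY2]; see also [BK]).** *Let $H$ satisfy Condition 1.1, except that its entries need not be identically distributed.*

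*(i) For every $\varepsilon>0$, simultaneously for $|E|\le5$ and $N^{-1+\varepsilon}\le\eta\le5$,*
$$\max_{i,j}|G_{ij}(E+\mathrm i\eta)+q\,\delta_{ij}|\prec\sqrt{\frac{|\Im q|}{N\eta}}+\frac1{N\eta}.$$

*(ii) We have $|\lambda_i-\gamma_i|\prec N^{-2/3}\min(i,N+1-i)^{-1/3}$ and $\sup|\psi_\lambda|\prec1$. In particular, the spectrum is rigid.*

The circular ensemble of size $n$ consists of points $0\le\theta_1<\dots<\theta_n<1$ with density proportional to $\prod_{i<j}|\sin\pi(\theta_i-\theta_j)|^\beta$. Put
$$L^\circ(s)=\sum_j\log\big(1-e^{2\pi\mathrm i(s-\theta_j)}\big),\qquad\psi^\circ=-\frac1\pi\Im L^\circ,\qquad p_k=\sum_je^{-2\pi\mathrm ik\theta_j}.$$
Then $\#\{j:\theta_j\le s\}=ns+c_n+\psi^\circ(s)$, where $c_n=-\psi^\circ(0)$.

**Theorem 3.2 (Circular ensembles).**

*(i) [CMN] The sequence $\mathcal M(L^\circ,[0,1])-m_n$ is tight.*

*(ii) We have $\sup|\psi^\circ|\prec1$. Hence $|c_n|\prec1$ and $|\theta_j-j/n|\prec n^{-1}$.*

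*(iii) [W] The Wasserstein-1 distance between $(p_k)_{k\le d}$ and $(\sqrt{2k/\beta}\,g_k)_{k\le d}$ is $O(d^{7/2}/n)$, where the $g_k$ are independent standard complex Gaussians.*

Part (ii) follows from the bound $\mathbb Ee^{\pm\Im L^\circ(0)}\le n^C$, contained in the exact formulas of [KS]. One takes a union bound over the points $j/n$ and uses monotonicity of the counting function.

For $K\le N^{1/10}$ and $1\le k\le K$, let $f_k$ be $P_k$ multiplied by a smooth cutoff that equals $1$ for $|t|\le2+K^{-2}$ and $0$ for $|t|\ge2+2K^{-2}$. By Markov's polynomial inequality we may assume $\|f_k^{(j)}\|_\infty\le C_jK^{2j}$. The *modes* of a configuration are $X_k=\mathcal S_\lambda(f_k)$.

**Lemma 3.3.** *(i) Let $\lambda(t),\mu(t)$ solve (1.3) with the same Brownian motions, and put $\delta=\lambda-\mu$. Then $\max_i|\delta_i|$ is nonincreasing, and*
$$\frac d{dt}|\delta|^2=-\mathcal E-|\delta|^2,\qquad\mathcal E=\frac1N\sum_{i\ne j}\frac{(\delta_i-\delta_j)^2}{(\lambda_i-\lambda_j)(\mu_i-\mu_j)}.\tag{3.1}$$
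*If $\lambda(0)$ is rigid, then so is $\lambda(t)$, with bounds independent of $t$.*

*(ii) For a rigid configuration and $k,l\le K$,*
$$\mathcal LX_k=-\frac k2(X_k-\nu^0_k)+O_\prec\Big(\frac{K^C}N\Big),\qquad\frac1N\sum_if_k'(\lambda_i)f_l'(\lambda_i)=k^2\delta_{kl}+O_\prec\Big(\frac{K^C}N\Big).$$
*All these quantities are surely bounded by a power of $N$, so the estimates also hold in $L^1$.*

*Proof.* Subtracting the two equations gives
$$\dot\delta_i=-\frac1N\sum_{j\ne i}\frac{\delta_i-\delta_j}{(\lambda_i-\lambda_j)(\mu_i-\mu_j)}-\frac{\delta_i}2 .$$
The denominators are positive, which yields the first two claims. The third follows by taking $\mu$ stationary.

For (ii), Itô's formula gives
$$\mathcal L\,\mathcal S_\lambda(f)=\frac1{2N}\sum_{i,j}f'[\lambda_i,\lambda_j]-\frac12\sum_i\lambda_if'(\lambda_i)+\Big(\frac1\beta-\frac12\Big)\frac1N\sum_if''(\lambda_i).$$
With high probability we may replace $f_k$ by $P_k$. We use (1.2) and (1.4), with errors $O_\prec(K^C/N)$. The first term is $k\sum_iU_{k-2}(\lambda_i)-N\delta_{k2}$. Since $\int P_k\rho=-\delta_{k2}$, the first two terms add up to $-kX_k/2$. The last term is $k\nu_k^0/2$, because $\int P_k''\rho=k\mathbf 1_{\{k\text{ even}\}}$. The second estimate follows from (1.4) and orthonormality. ∎

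## 4. Universality for the maximum

Let $a>0$ be a small absolute constant, fixed in Section 6 after $c_0$. Put
$$T=N^{-a},\qquad\tau=T^{1/4},\qquad b=a/200 .$$
We call a Wigner matrix *divisible* if its parameters satisfy $w,v\ge\tau$ and it has the law of $e^{-T}A+(1-e^{-2T})^{1/2}W$, where $A$ is a Wigner matrix independent of $W$. Its spectrum is then that of $A$ evolved by DBM for time $2T$.

**Theorem 4.1 (Green function comparison for the maximum).** *For every Wigner matrix $H$ there is a divisible $H'$, with parameters within $O(\tau)$ of those of $H$, such that for large $N$, all intervals $I\subset[-4,4]$ and all $s$,*
$$\mathbb P\big(\mathcal M(L_H,I)>s\big)\le\mathbb P\big(\mathcal M(L_{H'},I_{1/N})>s-N^{-b/2}\big)+N^{-b}.$$
*The same holds with $H$ and $H'$ exchanged.*

**Theorem 4.2 (Green function comparison for the modes).** *The spectrum $\lambda$ of any Wigner matrix can be coupled with $(Z_k)$ so that $\mathcal S_\lambda\approx\mathcal Z$. In particular, $\|\mathcal S_\lambda\|_*$ is tight.*

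**Proposition 4.3 (Relaxation).** *If $\lambda,\mu$ are rigid and $\mathcal S_\lambda\approx\mathcal S_\mu$, then the laws of their DBM evolutions at time $2T$ are within $O(T)$ in total variation.*

**Proposition 4.4.** *Let $H$ be divisible, and let $(w,\kappa)$ be within $O(T)$ of its parameters. Then the law of its spectrum is within $O_\prec(\tau)$ of $\mathbb Q_{w,\kappa}$ in total variation.*

**Proposition 4.5.** *Theorem 1.2 holds for divisible matrices.*

We first deduce the main results from these statements.

*Proof of Theorem 1.2.* Apply Proposition 4.5 to $H'$ on two fixed intervals, one slightly smaller and one slightly larger than $I$. Then use Theorem 4.1. ∎

*Proof of Theorem 1.3.* With high probability, (1.1) reads $\mu_i=\Phi(x_i)$, where $\Phi(t)=t+V(t)/N$ and $V$ is a cubic polynomial satisfying
$$V=\Delta_1U_0+\frac{\Delta_2}2U_1+\frac\kappa4U_3+O_\prec(N^{-1})\tag{4.1}$$
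coefficientwise. We have $\Phi(E)-\Phi(x_i)=(E-x_i)(1+V[E,x_i]/N)$, and $q$ is $\frac12$-Hölder on $\mathbb R$. Hence, uniformly in $|E|\le4$,
$$L_\mu(\Phi(E))=L_W(E)+\int V[E,t]\rho(t)\,dt-V(E)q(E)+O_\prec(N^{-1/2}).$$
By the last identity in (1.2), the right side is $\widetilde L(E)+O_\prec(N^{-1/2})$. Moreover, $|\Phi(E)-E|\prec N^{-1}$.

Apply this with the parameters of $H'$, and combine it with Proposition 4.4 and Theorem 4.1. Finally, realize $Y_1,Y_2$ as affine functions of two fixed standard Gaussians. Returning to the parameters of $H$ then changes $\widetilde L$ by $O_\prec(\sqrt\tau)$. ∎

*Proof of Theorem 1.5.* We use the reverse heat flow of [ESY]. Let $p$ be the density of $\sqrt Nh_\alpha$, and let $t$ be $1-e^{-2T}$ times the variance of the same coordinate of $\sqrt NW$. Choose a fixed $J$ with $t^J\le N^{-10}$, and set
$$p_0=p+\mathbf 1_{\{|x|\le N^\varepsilon\}}\sum_{j=1}^J\frac{(-t/2)^j}{j!}p^{(2j)}.$$
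For small $\varepsilon$ we have $p/2\le p_0\le2p$.

Without the cutoff, $p_0$ has mass one, mean zero and variance $\operatorname{Var}(p)-t$. By Taylor's formula, its convolution with $\mathcal N(0,t)$ is then within $Ct^{J+1}$ of $p$ in $L^1$. The cutoff affects these statements by $O(N^{-10})$. We restore the mass, mean and variance by a normalization and an affine map. After the convolution this costs $O(N^{-9})$ in $L^1$.

Summing over the coordinates shows that $H$ is within $O(N^{-7})$ in total variation of a divisible matrix, whose parameters differ from those of $H$ by $O(T)$. Proposition 4.4 applies. ∎

The rest of this section proves Theorem 4.1. Put $\ell=N^{-1-b}$, $\eta=N^{-1-2b}$ and $L^\eta=L(\cdot+\mathrm i\eta)$.

**Lemma 4.6.** *Suppose that $\max|\lambda_i|\le3$ with high probability and that $\sup|\psi_\lambda|\prec1$. Then, for every interval $I$,*
$$\mathcal M(L_\lambda,I)\le\mathcal M(L^\eta_\lambda,I_\ell)+O_\prec(N^{-b}),\qquad\mathcal M(L^\eta_\lambda,I)\le\mathcal M(L_\lambda,I_\ell)+O_\prec(N^{-b}).$$

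*Proof.* Let $u=\Re(\omega L_\lambda)$. Since $L_\lambda(z)=\int\psi_\lambda(t)(z-t)^{-1}dt$, we have $\sup_E|u(E+\mathrm i\eta)|\prec1$, and $u$ is the Poisson integral of its boundary values. The Poisson kernel at height $\eta$ has mass at most $N^{-b}$ outside $[-\ell,\ell]$.

If $\omega=1$, then $u(E)\le u(E+\mathrm i\eta)+N\eta$, because $|q|\le1$. If $u=\Im L_\lambda=-\pi\psi_\lambda$, then $u(t)\ge u(E)-2N\ell$ on $[E-2\ell,E]$. Hence $u(E-\ell+\mathrm i\eta)\ge u(E)-O_\prec(N^{-b})$. The case $u=-\Im L_\lambda$ is symmetric.

This proves the first inequality, and it shows that $\sup_{\mathbb R}u_+\prec1$. The second inequality now follows from the Poisson representation. ∎

**Lemma 4.7.** *Let $H$ be as in Theorem 3.1, and let $G^t$ be the Green function of $H+tE_\alpha$. Then $\max_{i,j}|G^t_{ij}(E+\mathrm i\eta)|\prec N^{2b}$, simultaneously for all real $E$ and all $|t|\le N^{-1/3}$.*

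*Proof.* Let $\eta_0=N^{-1+\varepsilon}$. By Theorem 3.1 and the resolvent identity, with high probability $\max|G^t_{ij}(E_0+\mathrm i\eta_0)|\le3$ for all $|E_0|\le4$. By the spectral decomposition, the eigenvalues $\lambda_k^t$ and eigenvectors $\mathbf u_k$ of $H+tE_\alpha$ satisfy
$$\sum_{k:|\lambda^t_k-E_0|\le\eta_0}|\mathbf u_k(i)|^2\le2\eta_0\,\Im G^t_{ii}(E_0+\mathrm i\eta_0)\le6\eta_0 .$$
Cover the spectrum by such windows and use the spectral decomposition at height $\eta$. The Cauchy–Schwarz inequality in each window gives $|G^t_{ij}(E+\mathrm i\eta)|\le C(\eta_0/\eta+\log N)$. ∎

*Proof of Theorem 4.1.* We match moments as in [EYY3, Lemma 3.4]. Let $s_3,s_4$ be the third and fourth moments of a standardized off-diagonal coordinate of $H$. Put $s_3'=(1-\tau)^{-3/2}s_3$ and $D=s_4-s_3^2\ge1$. There is a law with mean zero and variance one on the three roots of $t(t^2-s_3't-D)$. Its third and fourth moments are $s_3'$ and $s_3'^2+D$.

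Let $A'$ have these standardized off-diagonal laws and the diagonal law of $H$. Put $H'=\sqrt{1-\tau}A'+\sqrt\tau W$, which is divisible. The standardized off-diagonal coordinates of $H$ and $H'$ share three moments, and their fourth moments differ by $O(\tau)$. The values of $w$ also differ by $O(\tau)$.

Consider
$$\mathcal F(H)=N^{-b}\log\int_{I_\ell}\exp\big(N^b\,\Re(\omega L_H(E+\mathrm i\eta))\big)\,dE .$$
Since $L_H^\eta$ is $N^3$-Lipschitz, $\mathcal F(H)=\mathcal M(L_H^\eta,I_\ell)+O(N^{-b}\log N)$. Lemma 4.6 therefore gives
$$\mathcal M(L_H,I)-O_\prec(N^{-b})\le\mathcal F(H)\le\mathcal M(L_H,I_{2\ell})+O_\prec(N^{-b}),\tag{4.2}$$
and likewise for $H'$.

Let $g$ be a smooth step function on the scale $N^{-b}$. We have $\partial_\alpha^jL_H=(-1)^{j-1}(j-1)!\operatorname{Tr}(E_\alpha G)^j$. Lemma 4.7 and the chain rule yield $|\partial^j_\alpha g(\mathcal F)|\prec N^{4jb}$ for $j\le5$. This holds for every matrix that takes some coordinates from $H$ and the others from $H'$, even after one coordinate is moved by at most $N^{-1/3}$. These derivatives are also surely bounded by a power of $N$.

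Replace the coordinates one at a time. Expand around $h_\alpha=0$, to fourth order off the diagonal and to second order on it. This gives
$$|\mathbb Eg(\mathcal F(H))-\mathbb Eg(\mathcal F(H'))|\prec\tau N^{16b}+N^{-1/2+20b}\le N^{-2b}.$$
Together with (4.2), this proves the theorem. ∎

## 5. Green function comparison for the modes

*Proof of Theorem 4.2.* Let $K=\lceil N^{c_0}\rceil$ and $X=(X_1,\dots,X_K)$. Let $u:\mathbb R^K\to\mathbb R$ have all partial derivatives $u_k,u_{kl},\dots$ of orders one to five bounded by $2$. On functions of the spectrum,
$$\mathcal L=\frac12\sum_\alpha\big(s_\alpha\partial_\alpha^2-h_\alpha\partial_\alpha\big),$$
where $s_\alpha$ is the variance of the coordinate $\alpha$ in $W$. We compute $\mathbb E\mathcal Lu(X)$ from this formula and compare the result with Lemma 3.3.

*Derivatives of the modes.* By Fourier inversion and Duhamel's formula, $|\partial_\alpha^jX_k|\le K^C$ for all matrices and $1\le j\le5$. For finer estimates, let $\Gamma$ be the ellipse $|q|=1-1/K$. Its distance from $[-2,2]$ is at least $K^{-2}$. On $\Gamma$, Theorem 3.1 gives
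$$\max_{i,j}|G_{ij}+q\delta_{ij}|\prec\epsilon_N:=K^CN^{-1/2}.$$
For $|\Im z|\le N^{-1/2}$ we use here that $\|G'\|\le K^C$. Below, the exponent $C$ in $\epsilon_N$ may increase.

With high probability, for small $t$,
$$X_k(H+tE_\alpha)-X_k(H)=-\frac1{2\pi\mathrm i}\oint_\Gamma P_k'(z)\log\det(1+tE_\alpha G)\,dz .$$
Moreover, $(2\pi\mathrm i)^{-1}\oint_\Gamma P_k'q^l\,dz=k\delta_{kl}$.

For diagonal $\alpha$ the determinant is $1+tG_{ii}$. Thus $\partial_\alpha X_k=\delta_{k1}+O_\prec(\epsilon_N)$ and $\partial^2_\alpha X_k=2\delta_{k2}+O_\prec(\epsilon_N)$, so that
$$\partial_\alpha^2u(X)=u_{11}+2u_2+O_\prec(\epsilon_N).\tag{5.1}$$

For off-diagonal $\alpha$ the determinant is $1+tg_\alpha-t^2d_\alpha$, where
$$g_\alpha=\operatorname{Tr}E_\alpha G=O_\prec(\epsilon_N),\qquad d_\alpha=G_{ii}G_{jj}-G_{ij}G_{ji}=q^2+O_\prec(\epsilon_N).$$
The coefficients of $t,t^2,t^3,t^4$ in its logarithm are
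$$g_\alpha,\qquad-q^2+O_\prec(\epsilon_N),\qquad q^2g_\alpha+O_\prec(\epsilon_N^2),\qquad-q^4/2+O_\prec(\epsilon_N).$$
In particular, $\partial^2_\alpha X_k=4\delta_{k2}+O_\prec(\epsilon_N)$ and $\partial^4_\alpha X_k=48\delta_{k4}+O_\prec(\epsilon_N)$. Therefore
$$\partial_\alpha^4u(X)=48(u_4+u_{22})+O_\prec(\epsilon_N),\qquad\partial_\alpha^3u(X)=\oint_\Gamma R(z)g_\alpha(z)\,dz+O_\prec(\epsilon_N^2),\tag{5.2}$$
where $R$ does not depend on $\alpha$ and $|R|\le K^C$.

*The cumulant expansion.* Let $h$ be a centered real variable with cumulants $\mathsf c_j$. Then [LyP, Proposition 3.1]
$$\mathbb Ehf(h)=\sum_{j=1}^r\frac{\mathsf c_{j+1}}{j!}\mathbb Ef^{(j)}(h)+O\big(\mathbb E|h|^{r+2}\|f^{(r+1)}\|_\infty\big).$$
We use $r=1$ on the diagonal and $r=3$ off it. The remainders add up to $O(\epsilon_N)$.

The off-diagonal third cumulants are $O(N^{-3/2})$ and take one value for the real parts and one for the imaginary parts. Splitting $\{i<j\}$ into dyadic rectangles shows that $\sum_{i<j}G_{ij}$ and $\sum_{i<j}G_{ji}$ are $O(N\log N\,\|G\|)$. By (5.2), the third cumulants therefore contribute $O_\prec(\epsilon_N)$.

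The off-diagonal fourth cumulants sum to $\kappa/2+O(1/N)$. Hence (5.1) and (5.2) give
$$\mathbb E\mathcal Lu(X)=-(w-2/\beta)\,\mathbb E\big(\tfrac12u_{11}+u_2\big)-2\kappa\,\mathbb E(u_{22}+u_4)+O(\epsilon_N).$$
On the other hand, Lemma 3.3(ii) gives
$$\mathbb E\mathcal Lu(X)=\mathbb E\sum_k\Big(\frac{k^2}\beta u_{kk}-\frac k2(X_k-\nu_k^0)u_k\Big)+O(\epsilon_N).$$
Subtracting, we obtain
$$\mathbb E\mathcal Au(X)=O(\epsilon_N),\qquad\mathcal A=\sum_{k\le K}\frac k2\big(\sigma_k^2\partial_k^2-(x_k-\nu_k)\partial_k\big).\tag{5.3}$$

*The coupling.* The operator $\mathcal A$ generates an Ornstein–Uhlenbeck semigroup whose invariant law is that of $Z=(Z_k)_{k\le K}$. Suppose $g$ has partial derivatives of orders one to five bounded by $1$. Then $u=-\int_0^\infty(e^{t\mathcal A}g-\mathbb Eg(Z))\,dt$ satisfies our assumptions, even if some $\sigma_k$ vanish. So (5.3) gives $|\mathbb Eg(X)-\mathbb Eg(Z)|=O(\epsilon_N)$.

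Mollifying a Lipschitz function on the scale $N^{-1/10}$, we conclude that the Wasserstein-1 distance between $X$ and $Z$ is $O(K^CN^{-1/10})$. We fix $c_0$ so small that this is $O(N^{-c_0})$, and take an optimal coupling.

Finally, let $\|f\|_{C^6}\le1$. The derivative of $f-\sum_{k\le K}\hat f_kP_k$ is $O(K^{-3})$ on $[-2,2]$, and its second derivative is bounded for $|t|\le2+N^{-1/3}$. By (1.4), its linear statistic is $O_\prec(K^{-3})$. Also, $\mathbb E\sum_{k>K}k^{-6}|Z_k|=O(K^{-4})$. Hence $\mathcal S_\lambda\approx\mathcal Z$. ∎

## 6. Relaxation in total variation

In this section $K=\lceil T^{-4}\rceil$.

*Proof of Proposition 4.3.* After changing $\lambda,\mu$ on an event of negligible probability, we may assume that $|\lambda-\gamma|$ and $|\mu-\gamma|$ are at most $1$. Drive both evolutions by the same Brownian motions, so that $|\delta(t)|\le2$.

*The low modes stay close.* Put $D_k=X_k(\lambda)-X_k(\mu)$. At each time $|D_k|\prec K^C$, and by assumption $\mathbb E|D_k(0)|\le K^CN^{-c_0}$. By Lemma 3.3, the drift of $D_k$ is $-kD_k/2$, up to an error $K^C/N$ in $L^1$. Its quadratic variation grows at a rate of at most $K^C|\delta|^2/N$. It follows that $\mathbb E|D_k(t)|\le K^CN^{-c_0}$ for $t\le1$, and the same bound holds for $\mathbb ED_k(t)^2$.

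Taylor's formula and rigidity give $D_k=k\sum_iU_{k-1}(\gamma_i)\delta_i+O_\prec(K^C/N)$. Therefore
$$\mathbb E\sum_{l<K}\Big(\sum_iU_l(\gamma_i)\delta_i(t)\Big)^2\le K^CN^{-c_0}.\tag{6.1}$$

*The other modes decay.* Let $r=1-K^{-1/2}$. For $s=2\cos\alpha$ and $s'=2\cos\alpha'$, consider the Poisson kernel
$$Q(s,s')=\sum_{l\ge0}r^lU_l(s)U_l(s')=\frac{1-r^2}{|1-re^{\mathrm i(\alpha+\alpha')}|^2\,|1-re^{\mathrm i(\alpha-\alpha')}|^2}\le\frac{2K^{-1/2}}{K^{-2}+r^2(s-s')^2}.$$
Write $Q_{ij}=Q(\gamma_i,\gamma_j)$. At each time, with high probability, $(\lambda_i-\lambda_j)(\mu_i-\mu_j)\le2(\gamma_i-\gamma_j)^2+K^{-2}$ for all $i,j$. On this event,
$$CK^{-1/2}\mathcal E\ge\frac1{2N}\sum_{i,j}Q_{ij}(\delta_i-\delta_j)^2=\sum_i\delta_i^2\,\frac1N\sum_jQ_{ij}-\frac1N\sum_{l\ge0}r^l\Big(\sum_iU_l(\gamma_i)\delta_i\Big)^2 .$$
Here $N^{-1}\sum_jQ_{ij}=1+O(K^C/N)$. The terms with $l\ge K$ contribute at most $|\delta|^2\sum_{l\ge K}r^l(l+1)^2=o(|\delta|^2)$.

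By (3.1) and (6.1), the function $e(t)=N\,\mathbb E|\delta(t)|^2$ therefore satisfies
$$e'(t)\le-c\sqrt K\,\big(e(t)-K^CN^{-c_0}\big).$$
Since $T\sqrt K\ge N^a$, we obtain $e(T)\le2K^CN^{-c_0}$.

*From distance to total variation.* Condition on the configurations at time $T$. The law of $\lambda(2T)$ is that of the spectrum of $e^{-T/2}\operatorname{diag}\lambda(T)+(1-e^{-T})^{1/2}W$, and similarly for $\mu$. These two Gaussian matrices differ only in their means, so their total variation distance is at most $C|\delta(T)|\sqrt{N/T}$. Its expectation is at most $K^CN^{-c_0/2}$. We fix $a$ so small that this is at most $T$. ∎

To identify the resulting law, we compute the density of $\mathbb Q_{w,\kappa}$ by a change of variables, in the manner of [S, BFG]. Let $\Omega=\{\lambda:|\lambda-\gamma|\le N^{-2/5}\}$. Let $\Lambda=\Lambda_{w,\kappa}$ be the density of $(Z_1,Z_2,Z_4)$ divided by the same density for the parameters $(2/\beta,0)$, evaluated at $(X_1,X_2,X_4)$.

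**Lemma 6.1.** *If $w,v\ge\tau/2$, then $\mathbb Q_{w,\kappa}-\mathbf 1_\Omega\Lambda\,\mathbb G$ has total variation $O(N^{-1/2})$.*

*Proof.* Put $\bar x=N^{-1}\sum x_i$ and $R=\sum(x_i-\bar x)^2-N$. Under $\mathbb G$, the variables $N\bar x$, $R$ and $\hat x$ are independent. The first is $\mathcal N(0,2/\beta)$, and $\beta N(N+R)/2$ is chi-squared with $N-1+\beta N(N-1)/2$ degrees of freedom. By Stirling's formula, for $|R|\le CN^{1/10}$ the density of $R$ is that of $\mathcal N(2/\beta-1,4/\beta)$ times $1+O(N^{-7/10})$.

When $Y_2>-N$, the vector $y$ in (1.1) has coordinates $(Y_1,Y_2,\hat x)$. Its density relative to $\mathbb G$ thus gives the first two factors of $\Lambda$, evaluated at $N\bar y$ and $R(y)$.

Now let $V=\kappa U_3/4$. On $[-3,3]^N$ the map $y\mapsto\mu$ is injective. It multiplies the density relative to $\mathbb G$ by $e^J$, where
$$J=\frac{\beta N}4\big(|\mu|^2-|y|^2\big)-\frac\beta2\sum_{i\ne j}\log\Big(1+\frac{V[y_i,y_j]}N\Big)-\sum_i\log\Big(1+\frac{V'(y_i)}N\Big).$$
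Expand the logarithms to second order, and use
$$\sum_iy_iU_3(y_i)-\frac1N\sum_{i,j}U_3[y_i,y_j]=\sum_iP_4(y_i)-N\bar y^2,$$
together with $\int U_3^2\rho=\int U_3'\rho=1$ and $\iint U_3[s,t]^2\rho(s)\rho(t)\,ds\,dt=3$. For $\mu\in\Omega$ this gives
$$J=\frac{\beta\kappa}8\big(X_4(y)-\nu_4^0\big)+\frac{\beta\kappa^2}{16}+O(N^{-4/5}).$$
On the same set, $(X_1,X_2,X_4)(\mu)=(N\bar y,R(y),X_4(y)+\kappa)+O(N^{-4/5})$. Hence $e^J$ gives the third factor, and the resulting density on $\Omega$ is $\Lambda\,(1+O(N^{-1/2}))$. The events we have discarded have negligible probability. ∎

*Proof of Proposition 4.4.* First let $(w,\kappa)$ be the parameters of $A$, and let $\mu$ be given by (1.1). By (4.1), $\mu$ is rigid, and uniformly in $\|f\|_{C^6}\le1$,
$$\mathcal S_\mu(f)=\mathcal S_x(f)+\Delta_1\hat f_1+\Delta_2\hat f_2+\kappa\hat f_4+O_\prec(N^{-1}).$$
So the first two modes of $W$ are replaced by $Y_1,Y_2$, and the fourth is shifted by $\kappa$. By Theorem 4.2, applied to $W$ and to $A$, we can couple $\mu$ with the spectrum $\lambda$ of $A$ so that $\mathcal S_\lambda\approx\mathcal S_\mu$. Proposition 4.3 shows that the spectral law of $H$ is within $O(T)$ of the law of $\mu(2T)$.

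Next let $g=\mathbf 1_\Omega\Lambda$. By reversibility, Jensen's inequality and Lemma 6.1,
$$d_{\rm TV}\big(\mu(2T),\mu(0)\big)\le\int(g-\mathcal P_{2T}g)_+\,d\mathbb G+\frac C{\sqrt N}\le\mathbb E\Big[\mathbf 1_\Omega(\mu(0))\Big(1-\frac{g(\mu(2T))}{g(\mu(0))}\Big)_+\Big]+\frac {C'}{\sqrt N}.$$
Both configurations lie in $\Omega$ with high probability. For $k\le4$ we have $|X_k|\prec1$, and Lemma 3.3 gives $\mathbb E|X_k(\mu(2T))-X_k(\mu(0))|\prec\sqrt T$. The function $\log\Lambda$ is quadratic with coefficients $O(1/\tau)$. So the right side is $O_\prec(\sqrt T/\tau)=O_\prec(\tau)$.

Finally, changing the parameters by $O(T)$ changes $\log\Lambda$ by $O_\prec(T/\tau^2)$. By Lemma 6.1, this changes $\mathbb Q_{w,\kappa}$ by $O_\prec(\tau)$. ∎

## 7. Comparison with the circular ensemble

Let $H$ be divisible. Fix $\vartheta\in(0,1]$ and put $n=\lfloor\vartheta N\rfloor$. Fix compact intervals $J_0\subset J_1\subset\dots\subset J_4\subset(-2,2)$, each in the interior of the next, with $\int_{J_4}\rho<\vartheta$. Choose an integer $i_0$ so that
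$$\Theta=(NF-i_0)/n$$
maps $J_4$ into a fixed compact subset of $(0,1)$.

**Lemma 7.1.** *Let $I'$ be a fixed compact interval in the interior of $J_0$. One can couple a circular ensemble of size $n$, a tight sequence $R_N$, and a configuration $y$ whose law is within $o(1)$ of the spectral law of $H$ in total variation, so that with high probability*
$$\mathcal M(L_y,I')\le\mathcal M(L^\circ,[0,1])+R_N,\qquad\mathcal M(L^\circ,\Theta(I'))\le\mathcal M(L_y,J_0)+R_N .$$

*Proof of Proposition 4.5.* For the upper bound, take $\vartheta=1$ and $I'=I$, and use Theorem 3.2(i).

For the lower bound, fix $\varepsilon>0$ and take $\vartheta=\int_I\rho$. Choose $J_4$ in the interior of $I$, and choose $I'$ with $\int_{I'}\rho\ge(1-\varepsilon)\vartheta$. The arc $\Theta(I')$ has length at least $1-\varepsilon$. By rotation invariance, with probability at least $1-\varepsilon$ the supremum over this arc is within $1$ of the supremum over the circle. Since $m_n-m_N=O(1)$, Lemma 7.1 and Theorem 3.2(i) give
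$$\limsup_{s\to\infty}\limsup_{N\to\infty}\mathbb P\big(\mathcal M(L_H,I)<m_N-s\big)\le\varepsilon .$$
As $\varepsilon$ is arbitrary, the proof is complete. ∎

*Proof of Lemma 7.1.* Let $x$ now denote the spectrum of $A$.

*Step 1: matching the counting functions.* We have $\mathcal Z(f)=-\int f'\psi_\infty$, where
$$\psi_\infty(2\cos\alpha)=-\sum_k\frac{Z_k\sin k\alpha}{\pi k}.$$
This Gaussian field has a smooth mean on $(-2,2)$. Up to a smooth kernel of rank at most two, its covariance is
$$\frac1{\beta\pi^2}\log\left|\frac{\sin((\alpha+\alpha')/2)}{\sin((\alpha-\alpha')/2)}\right|.$$

Let $\psi^\circ_\infty$ be obtained from the Fourier series of $\psi^\circ$ by replacing $p_k$ with $\sqrt{2k/\beta}\,g_k$. Its covariance is $-(\beta\pi^2)^{-1}\log|2\sin\pi(s-s')|$. Theorem 3.2(iii) with $d=\lfloor n^{1/7}\rfloor$, together with the bound $|p_k|\prec k$ from part (ii), gives a coupling with
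$$\mathbb E\sup_{\|\varphi\|_{C^5}\le1}\Big|\int\varphi\,(\psi^\circ-\psi^\circ_\infty)\Big|=O(n^{-1/2}),\tag{7.1}$$
where $\varphi$ ranges over periodic functions.

On $J_4$, the covariances of $\psi_\infty$ and $\psi_\infty^\circ\circ\Theta$ have the same logarithmic singularity. Their difference $\mathsf R$ is smooth, uniformly in $N$. We now argue in the spirit of [JSW]. Extend $\mathsf R$ to a smooth symmetric periodic kernel, with matrix $(\mathsf R_{kl})$ in the real Fourier basis. Let $\mathsf R_0$ be diagonal in that basis, with entries $\sum_l|\mathsf R_{kl}|$. Then $\mathsf R_0$ and $\mathsf R_0+\mathsf R$ are smooth covariance kernels. Adding independent Gaussian functions with these covariances to $\psi_\infty-\mathbb E\psi_\infty$ and to $\psi^\circ_\infty\circ\Theta$, respectively, produces fields with the same law.

There is therefore a coupling in which
$$\psi_\infty=\psi_\infty^\circ\circ\Theta+\Xi\quad\text{on }J_4,\tag{7.2}$$
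where every $C^m$ norm of $\Xi$ has bounded moments of all orders. We glue this coupling to (7.1) and to the coupling of Theorem 4.2 for $A$.

*Step 2: a hybrid configuration.* For $\gamma_i\in J_4$, put $\mu_i=\Theta^{-1}(\theta_{i-i_0})$. This is well defined with high probability, and $|\mu_i-\gamma_i|\prec N^{-1}$. Let $h=(c_n-\Xi)/\rho$. Let $\chi$ be a smooth cutoff that equals $1$ near $J_3$ and is supported in the interior of $J_4$. Define $y$ as the increasing rearrangement of
$$x_i+\chi(\gamma_i)\Big(\mu_i+\frac{h(\mu_i)}N-x_i\Big),$$
and put $y=x$ on the exceptional event. Then $\max|y_i-x_i|\prec N^{-1}$. With high probability, the rearrangement does not affect the indices in $\mathcal J=\{i:\gamma_i\in J_3\}$.

Let $\|f\|_{C^6}\le1$ and $\varphi=\chi f'$. Comparing the counting functions of $x$ and $\mu$, we get
$$\sum_i\varphi(\gamma_i)(\mu_i-x_i)=\int\varphi\,(\psi_x-c_n-\psi^\circ\circ\Theta)+O_\prec(N^{-1}).$$
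The term involving $h$ contributes $\int\varphi\,(c_n-\Xi)$. Hence, uniformly in $f$,
$$\mathcal S_y(f)-\mathcal S_x(f)=\int\varphi\,(\psi_x-\psi^\circ\circ\Theta-\Xi)+O_\prec(N^{-1}).$$
By Step 1, $\mathcal S_y\approx\mathcal S_x$.

Run (1.3) from $x$ and from $y$ with the same Brownian motions, independent of everything constructed so far. By Proposition 4.3, the law of $y(2T)$ is within $O(T)$ of the spectral law of $H$.

*Step 3: the inserted points follow a stationary circular ensemble.* As for the local measures of [EY], freeze the points $\theta_{i-i_0}$ with $i\notin\mathcal J$. Let the others follow the Langevin dynamics of their conditional law, in the coordinates $\mu_i$:
$$d\mu_i=\sqrt{\frac2{\beta N}}\,dB_i+\frac1N\Big(\sum_{j\ne i-i_0}\pi\Theta'(\mu_i)\cot\pi\big(\Theta(\mu_i)-\theta_j\big)+\frac{\Theta''(\mu_i)}{\beta\,\Theta'(\mu_i)}\Big)dt .$$
In the negligible case that the two frozen neighbors are not both in $\Theta(J_4)$, we keep all points fixed. Since $\beta\ge1$, there are no collisions, and the process is reversible. So $\theta(t)$ is a circular ensemble at every time.

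The rigidity bounds hold simultaneously for all $t\le2T$. For $x(t)$ this follows from a union bound on a fine time grid and the continuity of the matrix flow. It passes to $y(t)$ by Lemma 3.3(i). For $\mu(t)$ we use the same grid: by reversibility, the increments of each coordinate are averages of forward and backward Brownian increments [LZ].

Let $\gamma_i\in J_2$, and remove the singular sum over $\mathcal J$ from the drift of $y_i$ and from that of $\mu_i$. What remains are sums of smooth functions, which rigidity lets us replace by integrals. The principal value of the cotangent over the circle is zero, and $\mathrm{p.v.}\int\rho(s)(t-s)^{-1}ds=t/2$. Hence in both cases the remainder is
$$-\,\mathrm{p.v.}\int_{J_3}\frac{\rho(s)}{\gamma_i-s}\,ds+O_\prec(N^{-1}).\tag{7.3}$$

Fix a small $\varepsilon>0$ and put $\varsigma=N^{-1+\varepsilon}$. Let $\chi_1\ge0$ be smooth, equal to $0$ near $J_1$, and equal to $1$ outside a compact subset of the interior of $J_2$. Set
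$$\Phi(s)=s+\frac{h(s)}N+\varsigma\chi_1(s),\qquad e_i=y_i-\Phi(\mu_i)\quad(i\in\mathcal J).$$
We restrict to $\|h\|_{C^2}\le N^{\varepsilon/2}$ and stop when a rigidity bound fails by a factor $N^{\varepsilon/2}$. Initially $e_i\le0$ for all $i\in\mathcal J$. Until the stopping time, $e_i<0$ whenever $\gamma_i\notin J_2$.

For $\gamma_i\in J_2$, Itô's formula and (7.3) give
$$de_i=\frac1N\sum_{j\in\mathcal J\setminus\{i\}}\Big(\frac1{y_i-y_j}-\frac{\Phi[\mu_i,\mu_j]^2}{\Phi(\mu_i)-\Phi(\mu_j)}\Big)dt+O(\varsigma)\,dt+O(\varsigma N^{-1/2})\,dB_i .$$
Here we used $\Phi'(\mu_i)-\Phi[\mu_i,\mu_j]=O(\varsigma|\mu_i-\mu_j|)$.

For $i>j$, write $Y=y_i-y_j>0$, $M=\Phi(\mu_i)-\Phi(\mu_j)>0$ and $\phi=\Phi[\mu_i,\mu_j]=1+O(\varsigma)$. Then $e_i-e_j=Y-M$, and
$$(Y-M)\Big(\frac1Y-\frac{\phi^2}M\Big)=1+\phi^2-\frac MY-\phi^2\frac YM\le(1-\phi)^2\le C\varsigma^2 .\tag{7.4}$$

Let $p\ge3$ and $\mathcal W=\sum_{i\in\mathcal J}(e_i)_+^p$. The difference $(e_i)_+^{p-1}-(e_j)_+^{p-1}$ equals $e_i-e_j$ times a number between $0$ and $p\big((e_i)_+^{p-2}+(e_j)_+^{p-2}\big)$. Symmetrizing the singular terms and using (7.4), we bound the drift of $\mathcal W$ by
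$$C_p\sum_i\big(\varsigma(e_i)_+^{p-1}+\varsigma^2(e_i)_+^{p-2}\big)\le\frac{C_p'}T\Big(\mathcal W+N(\varsigma\sqrt T)^p\Big).$$
Gronwall's inequality gives $\mathbb E\mathcal W\le C_p''N(\varsigma\sqrt T)^p$ for the stopped process at time $2T$.

The same argument, with $-\chi_1$ and negative parts, gives the opposite bound. Let $\Phi_0=\mathrm{id}+h/N$. Since $p$ and $\varepsilon$ are arbitrary, at time $2T$ we have
$$|y_i-\Phi_0(\mu_i)|\prec\frac{\sqrt T}N\qquad\text{for all }i\text{ with }\gamma_i\in J_1 .\tag{7.5}$$

*Step 4: comparing the polynomials.* From now on $y,\mu,\theta$ are taken at time $2T$. Let $y'$ be obtained from $y$ by replacing $y_i$ with $\Phi_0(\mu_i)$ whenever $\gamma_i\in J_1$. By (7.5) and $\sup|\psi_y|\prec1$,
$$\sup_E|L_y^\eta(E)-L_{y'}^\eta(E)|\prec\sqrt T\,N^{2b}\le N^{-b}.$$
By Lemma 4.6, each of the maxima for $y$ and $y'$ is bounded by the other, up to an error $o(1)$ and an enlargement of the interval by $2\ell$. Also, $\|\mathcal S_{y'}\|_*$ is tight, by (7.5), Step 2 and Theorem 4.2.

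Put $\Psi=\Theta\circ\Phi_0^{-1}$, so that $\Psi(y_i')=\theta_{i-i_0}$ for $\gamma_i\in J_1$. With high probability, the derivatives of $\Psi$ and $\Psi^{-1}$ of each fixed order are bounded. Since $\rho h=c_n-\Xi$,
$$|\Psi-\Theta|\prec N^{-1},\qquad n\Psi'=N\rho+\Xi'+O_\prec(N^{-1}).\tag{7.6}$$
For periodic $f$, write $\mathcal S^\circ(f)=\sum f(\theta_j)-n\int_0^1f$. The norm $\|\mathcal S^\circ\|_*$ is tight by (7.1) and stationarity.

Let $\chi_0$ be a smooth cutoff that equals $1$ near $J_0$ and is supported in the interior of $J_1$. For $E\in J_0$, put $l_E=\chi_0\log(E+\mathrm i0-\cdot)$. The function $(1-\chi_0)\log(E+\mathrm i0-\cdot)$ is smooth on $[-3,3]$, uniformly in $E$. So (7.6) gives
$$L_{y'}(E)=\mathcal S_{y'}(l_E)+O(\|\mathcal S_{y'}\|_*)=\mathcal S^\circ(l_E\circ\Psi^{-1})+O\big(1+\|\Xi\|_{C^1}+\|\mathcal S_{y'}\|_*\big).$$

The functions $l_E\circ\Psi^{-1}$ and $\log(1-e^{2\pi\mathrm i(\Psi(E)-\cdot)})$ have the same logarithmic singularity and the same jump at $\Psi(E)$. Their difference is therefore smooth on the circle, uniformly in $E$. The second function has integral zero. We conclude that
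$$\sup_{E\in J_0}\big|L_{y'}(E)-L^\circ(\Psi(E))\big|\le C\big(1+\|\Xi\|_{C^1}+\|\mathcal S_{y'}\|_*+\|\mathcal S^\circ\|_*\big).$$
The right side is tight. Since $I'$ lies in the interior of $J_0$ and $|\Psi-\Theta|\prec N^{-1}$, both inequalities of the lemma follow. ∎
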